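\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OMv}{\textsf{OMv}}
\newcommand{\OuMv}{\textsf{OuMv}}
\newcommand{\DSI}{\textsf{DSI}}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\dist}{dist}

\title{A Converse to \OMv-Hardness:\\ Equivalences and Faster Algorithms for Dynamic Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{Online Boolean Matrix-Vector Multiplication} (\OMv), an $n\times n$ matrix is multiplied with $n$ vectors, and each product is due before the next vector is revealed. Henzinger, Krinninger, Nanongkai and Saranurak conjectured that this takes time $n^{3-o(1)}$, and they derived tight lower bounds for many dynamic problems.

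We prove that, for the basic graph problems among these, the implication is an equivalence. A truly subcubic algorithm for \OMv{} gives truly subcubic total update time for partially dynamic transitive closure and exact all-pairs distances, and for incremental bipartite matching. It also gives truly sublinear amortized update time, with truly subquadratic query time, for fully dynamic reachability, shortest paths, subgraph connectivity and triangle detection. So the hardness of any one of these problems implies the conjecture and all its consequences. The same is true of the cubic bottleneck of context-free language reachability.

Unconditionally, our reduction saves a factor $2^{\Omega(\sqrt{\log n})}$ for each of these problems. For example, context-free language reachability can be solved in randomized time $n^3/2^{\Omega(\sqrt{\log n})}$.
\end{abstract}

\section{Introduction}

An algorithm for \OMv{} first receives an $n\times n$ Boolean matrix $M$. It then receives vectors $v_1,\dots,v_n$, and it must output the Boolean product $Mv_i$ before it learns $v_{i+1}$. The fastest known algorithm is due to Larsen and Williams \cite{LW17} and takes time $n^3/2^{\Omega(\sqrt{\log n})}$. Henzinger, Krinninger, Nanongkai and Saranurak \cite{HKNS15} proposed the following.

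\begin{conjecture}[\OMv{} conjecture]\label{conj}
There is no $\epsilon>0$ for which \OMv{} can be solved in time $O(n^{3-\epsilon})$ with error probability at most $1/3$.
\end{conjecture}

Their main theorem \cite[Theorem 2.7]{HKNS15} transfers this hardness to the problem \OuMv, in which pairs $(u_i,v_i)$ arrive and only the bits $u_i^\top Mv_i$ are required. From there they reach a long list of dynamic problems.

It has become more pressing to know what these lower bounds rest on. The 3SUM, APSP and hyperclique hypotheses have recently been refuted \cite{AV26,Fis26}, and refutations of ETH and SETH have been announced (see the account in \cite{Chu26}). If Conjecture~\ref{conj} fell as well, could the lower bounds be rescued by a weaker hypothesis? We show that for the basic graph problems they could not: these lower bounds are \emph{equivalent} to the conjecture.

\subsection{\OMv-Completeness of Dynamic Problems}

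Table~\ref{tab} lists the problems. Graphs have $n$ vertices and are unweighted. Distances are exact, in directed or undirected graphs. In \emph{set intersection}, one maintains $O(n)$ subsets of $[n]$ and asks for the least common element of two of them.

Each problem comes with a query threshold $Q\in\{n,n^2\}$. We say that it is \emph{solved with saving $K$} if a bounded-error randomized algorithm handles any initial instance, $t_u$ updates and $t_q$ queries in total time
\[
\tO\bigl((n^3+t_u\,n+t_q\,Q)/K\bigr),
\]
preprocessing included. For a partially dynamic problem, this corresponds to total update time $\tO(n^3/K)$. For a fully dynamic problem, it corresponds to amortized update time $\tO(n/K)$, where the initial instance counts as $n^2$ updates.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|c|l|l|}
\hline
Problem & Updates & $Q$ & Hardness & Converse\\
\hline\hline
Set intersection & insert and delete & $n$ & immediate & Theorem~\ref{thm:dsi}\\
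$s$-$t$ subgraph connectivity & vertices on and off & $n^2$ & \cite[Lem.~3.1]{HKNS15} & Lemma~\ref{lem:bfs}\\
$s$-$t$ reachability & insert and delete & $n^2$ & \cite[Sec.~3.1]{HKNS15} & Lemma~\ref{lem:bfs}\\
Strong connectivity & insert and delete & $n^2$ & \cite[Sec.~3.1]{HKNS15} & Lemma~\ref{lem:bfs}\\
$s$-$t$ distance & insert and delete & $n^2$ & \cite[Lem.~3.2]{HKNS15} & Lemma~\ref{lem:bfs}\\
Triangle detection & insert and delete & $n^2$ & \cite[Lem.~3.3]{HKNS15} & Lemma~\ref{lem:tri}\\
\hline
Transitive closure & one direction & $n$ & \cite[Lem.~4.7]{HKNS15} & Lemma~\ref{lem:tc}\\
$s$-$t$ distance & one direction & $n^2$ & \cite[Lem.~4.1]{HKNS15} & Lemma~\ref{lem:apsp}\\
Single-source distances & one direction & $n$ & \cite[Lem.~4.5]{HKNS15} & Lemma~\ref{lem:apsp}\\
All-pairs distances & one direction & $n$ & \cite[Lem.~4.6]{HKNS15} & Lemma~\ref{lem:apsp}\\
Bipartite matching size & insert only & $n^2$ & \cite{Dah16} & Lemma~\ref{lem:match}\\
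\hline
\end{tabular}
\caption{Problems equivalent to \OMv. Each row marked ``one direction'' stands for two problems, the incremental and the decremental one.}
\label{tab}
\end{table}

\begin{theorem}\label{thm:main}
Let $P$ be any problem in Table~\ref{tab}.
\begin{enumerate}
\item $P$ can be solved with saving $n^{\Omega(1)}$ if and only if Conjecture~\ref{conj} is false. More precisely, an $O(n^{3-\epsilon})$-time algorithm for \OMv{} gives saving $n^{\Omega(\epsilon^2)}$.
\item Unconditionally, $P$ can be solved with saving $2^{\Omega(\sqrt{\log n})}$.
\end{enumerate}
\end{theorem}

The ``only if'' direction of part~1 is from \cite{HKNS15,Dah16}. Our contributions are the ``if'' direction and part~2.

\paragraph{Partially Dynamic Problems.}
The classical total update time for transitive closure \cite{Ita86,Lac13} and for exact single-source distances \cite{ES81} is $O(mn)$, which is cubic in dense graphs. We obtain $n^3/2^{\Omega(\sqrt{\log n})}$ with constant query time. Also, a polynomial improvement for any one row of the table carries over to all other rows. For example, a truly subcubic incremental algorithm for transitive closure would give a truly subcubic decremental algorithm for exact distances.

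\paragraph{Fully Dynamic Problems.}
We maintain whether a graph has a triangle in amortized time $n/2^{\Omega(\sqrt{\log n})}$ per update. With the same update time, we support breadth-first search in any induced subgraph in amortized time $n^2/2^{\Omega(\sqrt{\log n})}$.

\paragraph{Static Problems.}
Three static problems share the ``cubic bottleneck'' of program analysis \cite{AHU68,HM97}. They are context-free language (CFL) reachability, recognition by a two-way nondeterministic pushdown automaton (2NPDA), and Andersen's pointer analysis. The previous improvements known to us save only logarithmic factors \cite{Ryt85,Cha08}.

\begin{theorem}\label{thm:static}
CFL reachability for a fixed grammar, recognition by a fixed 2NPDA, and Andersen's analysis can be solved in randomized time $n^3/2^{\Omega(\sqrt{\log n})}$. If one of them has no truly subcubic randomized algorithm, then Conjecture~\ref{conj} holds, and so does every lower bound derived from it.
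\end{theorem}

\subsection{Discussions}

\paragraph{\OMv{} vs.\ Its Known Equivalents.}
It is shown in \cite[Section 2.2.1]{HKNS15} that \OuMv{} is equivalent to independent set queries, edge queries and 2-CNF queries. Hu and Polak \cite{HP24} proved that \OMv{} is equivalent to several non-Boolean online products. In all these problems the matrix is fixed and a query is a whole vector. Liu \cite{Liu24} proved that \OMv{} is equivalent to maintaining a $(1+\delta)$-approximate vertex cover of a fully dynamic bipartite graph, with polynomial dependence on $1/\delta$. These are the closest earlier results that we know. None of them covers the problems in Table~\ref{tab}.

\paragraph{\OMv{} vs.\ NFA Acceptance.}
Bringmann, Gr{\o}nlund, K\"unnemann and Larsen \cite{BGKL24} introduced the NFA Acceptance hypothesis. They showed that it implies both Conjecture~\ref{conj} and the cubic hardness of CFL reachability. By Theorem~\ref{thm:static}, the second consequence alone implies the first. CFL reachability was previously related to incremental transitive closure in \cite{SAOEG21}.

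\paragraph{Boolean vs.\ Counting Products.}
A graph search changes one coordinate of a vector $v$ and then needs one coordinate of $Mv$ at once. It is natural to recompute $Mv$ only occasionally and to patch it in between. Insertions into $v$ are easy to patch. Deletions would be easy too if we knew $Mv$ over the integers, but it is open whether the integer product reduces to the Boolean one \cite{HP24}. The Boolean product does not tell us when a row has lost its last witness.

Our main idea is to prepare for deletions before they happen (Lemma~\ref{lem:ant}). From a sample of the rows we construct a few small sets of columns, and we evaluate the product as if each of these sets had been deleted. Whichever $\alpha$ fraction of the columns is then really deleted, only an $\tO(\alpha^{4/3})$ fraction of the rows can run out of witnesses unexpectedly. Since $4/3>1$, we can afford to scan those rows.

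\paragraph{Borrowed Ideas.}
Cutting a matrix into small blocks to locate witnesses is standard \cite{VW10,HKNS15}. Lemma~\ref{lem:lw} adapts the algorithm of Larsen and Williams \cite{LW17} to listing, using the polynomial method as in \cite{AWY15}. The proof of Lemma~\ref{lem:ant} combines a harmonic potential, familiar from greedy set cover, with conditioning on a common neighbor, as in dependent random choice \cite{FS11}. Long distances are handled by sampled hubs \cite{UY91,Zwi02}.

\paragraph{Remark on Scope.}
We neither prove nor refute Conjecture~\ref{conj}. Our converses concern bounds in terms of $n$, that is, dense graphs, and they do not cover every problem of \cite{HKNS15}. See Section~\ref{sec:open}.

\subsection{Notation}

We use the word RAM with $O(\log n)$-bit words. Logarithms are binary, and $\tO$ hides factors polynomial in $\log n$. Operation sequences have length polynomial in $n$. All our guarantees on correctness and time hold \emph{with high probability} (w.h.p.), meaning with probability $1-n^{-c}$ for any desired constant $c$.

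Every query to a data structure in this paper has a unique correct answer. A guarantee for fixed operation sequences therefore extends to a caller that chooses operations according to earlier answers. Indeed, fix the caller's coins. The sequence that it produces when given correct answers is then fixed, and the real execution follows this sequence until the first error.

\subsection{Organization}

Section~\ref{sec:inter} reduces set intersection to \OMv. Sections~\ref{sec:full} and~\ref{sec:part} reduce the other problems of Table~\ref{tab} to set intersection. Corollaries~\ref{cor:full} and~\ref{cor:part} together are Theorem~\ref{thm:main}. Section~\ref{sec:further} proves Theorem~\ref{thm:static} and lists open problems.

\section{Intermediate Problems}\label{sec:inter}

\begin{definition}[\DSI]
In \emph{Dynamic Set Intersection} we are given $O(n)$ subsets $A_1,A_2,\dots$ of $[n]$. An update inserts one element into one set or deletes one element from one set. A query $(i,j)$ returns the least element of $A_i\cap A_j$, or reports that there is none.

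A function $K=K(n)$ with $1\le K\le n^{0.01}$ is \emph{achievable} if any $t$ operations can be handled in total time $\tO(n^{2.82}+tn/K)$.
\end{definition}

\begin{theorem}\label{thm:dsi}
Some $K=2^{\Omega(\sqrt{\log n})}$ is achievable. If \OMv{} can be solved in time $O(n^{3-\epsilon})$ with error probability at most $1/3$, where $0<\epsilon\le1$, then some $K=n^{\Omega(\epsilon^2)}$ is achievable.
\end{theorem}

The proof occupies this section. By padding, we assume that $n$ is a large power of two and that there are exactly $n$ sets. Until Section~\ref{sec:both} we work with a fixed matrix that has $n$ rows and $s$ columns, where $s\le n$ is a power of two. We view its rows as sets $N_1,\dots,N_n\subseteq[s]$ with constant-time membership tests.

\subsection{Listing Sparse Rows}

\begin{definition}[$\lambda$-listing]
A query is a set $V\subseteq[s]$. Its answer consists of the pairs $(x,N_x\cap V)$ for exactly those rows $x$ with $|N_x\cap V|\le s/\lambda$. An algorithm has \emph{speedup} $\sigma$ if it answers $q$ online queries in total time $\tO(ns\lambda+q\,ns/\sigma)$.
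\end{definition}

\begin{lemma}\label{lem:cond}
Suppose \OMv{} can be solved in time $O(n^{3-\epsilon})$ with error probability at most $1/3$, where $0<\epsilon\le1$. If $\lambda\le s$ is a power of four, then $\lambda$-listing has speedup $\lambda^{\epsilon/2}$.
\end{lemma}

\begin{proof}
Let $b=\sqrt\lambda$ and cut the matrix into $b\times b$ blocks. On each block run $O(\log n)$ independent copies of the \OMv{} algorithm, take majorities, and restart the copies after every $b$ queries. This takes total time
\[
\frac{ns}{b^2}\cdot\tO\bigl(\lceil q/b\rceil\, b^{3-\epsilon}\bigr)=\tO(nsb+q\,ns/b^{\epsilon}).
\]
For each row $x$ we learn which of the $s/b$ column groups meet $N_x\cap V$. If more than $s/\lambda$ groups do, we skip the row. Otherwise we scan these groups in time $O(bs/\lambda)=O(s/b)$, and we output $N_x\cap V$ if it is small enough.
\end{proof}

The unconditional version uses Coppersmith's theorem: over $\mathbb F_2$, an $N\times d$ matrix and a $d\times N$ matrix with $d\le N^{0.1}$ can be multiplied in time $N^2\log^{O(1)}N$ (\cite{Cop82}; see also the exposition in \cite{Wil18}).

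\begin{lemma}\label{lem:lw}
If $\lambda\ge16$ is a power of sixteen and $s\ge2^{4\log^2\lambda}$, then $\lambda$-listing has speedup $\lambda^{1/4}$.
\end{lemma}

\begin{proof}
Let $z=\lambda^{1/2}$ and $b=\lambda^{1/4}$. We treat each of the $n/s$ square blocks separately. For a block we store rectangles $U_1\times V_1,\dots,U_r\times V_r$, initially none. We also store a table marking the cells that they cover, and a list $E$ of the covered cells that contain a one.

Given $V$, sample $O(\lambda\log n)$ columns per row. By Chernoff's bound, this yields w.h.p.\ a set $U$ that contains every row with $|N_x\cap V|\le s/\lambda$ and no row with $|N_x\cap V|>2s/\lambda$. It suffices to list the at most $2s^2/\lambda$ ones in $U\times V$.

Next, sample $O(z\log n)$ cells. W.h.p.\ this lets us correctly assert one of two statements: $U\times V$ has at least $s^2/z$ uncovered cells, or it has at most $2s^2/z$. In the first case we add $U\times V$ to the stored rectangles and update the table and $E$ in time $O(s^2)$. This happens at most $z$ times, so $r\le z$ and $|E|\le 2zs^2/\lambda=2s^2/z$. In either case, $U\times V$ now has at most $2s^2/z$ uncovered cells. We find its covered ones by scanning $E$.

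To find the uncovered ones, choose independent uniform subsets $R_1,\dots,R_{\log z}$ of $[r]$, and define over $\mathbb F_2$
\[
F(x,y)=\prod_{j=1}^{\log z}\Bigl(1+\sum_{k\in R_j}[x\in U_k]\,[y\in V_k]\Bigr).
\]
An uncovered cell has $F=1$, and a covered cell has $F=1$ with probability $1/z$. By Markov's inequality, with probability at least $1/2$ at most $6s^2/z$ cells of $U\times V$ have $F=1$. Expanding the product gives $F(x,y)=\langle f(x),g(y)\rangle$ for vectors of dimension
\[
d\le(z+1)^{\log z}\le2^{(3/8)\log^2\lambda}\le(s/b)^{0.1}.
\]
All these vectors can be written down in time $\tO(sd)$.

Split the columns into groups of size $b$ and choose random bits $\xi_y$. For every $x\in U$ and every group $G$, compute $\langle f(x),\sum_{y\in G\cap V}\xi_y\,g(y)\rangle$. This takes $b$ applications of Coppersmith's theorem with $N=s/b$, hence time $\tO(s^2/b)$. The value is $0$ if $F$ vanishes on $\{x\}\times(G\cap V)$, and it is a uniform bit otherwise. So $O(\log n)$ repetitions identify, w.h.p., all pairs $(x,G)$ of the second kind.

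If there are more than $6s^2/z$ such pairs, we draw a new $F$; w.h.p.\ $O(\log n)$ attempts suffice. Otherwise we scan their cells in time $O(bs^2/z)=O(s^2/b)$, which finds all uncovered ones.

A block thus costs $O(zs^2)$ for storing rectangles and $\tO(s^2/b)$ per query.
\end{proof}

\subsection{Anticipating Deletions}

Let $H_j=1+\frac12+\dots+\frac1j$, with $H_0=0$, and write $H=H_s$. Consider a family $(B_x)_{x\in X}$ of subsets of $[s]$, with nonnegative weights $w(x)$ of total $w(X)$. For $C\subseteq[s]$ and $y\in[s]$, define
\[
\load_C(y)=\sum_{x\in X:\ y\in B_x\setminus C}\frac{w(x)}{|B_x\setminus C|}.
\]

\begin{lemma}[Peeling]\label{lem:peel}
Let $K\ge1$. Start with $C=\emptyset$, and add a column $y$ to $C$ as long as some $y$ has $\load_C(y)>w(X)HK/s$. The final set has $|C|\le s/K$, and every $D\subseteq[s]$ satisfies
\begin{equation}\label{eq:peel}
\sum_{x\in X:\ B_x\not\subseteq C}w(x)\,\frac{|(B_x\setminus C)\cap D|}{|B_x\setminus C|}\ \le\ w(X)\,\frac{HK|D|}{s}.
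\end{equation}
\end{lemma}

\begin{proof}
The potential $\sum_xw(x)H_{|B_x\setminus C|}$ lies between $0$ and $w(X)H$. Adding $y$ lowers it by exactly $\load_C(y)$, so at most $s/K$ columns are added. The left side of~\eqref{eq:peel} equals $\sum_{y\in D}\load_C(y)$.
\end{proof}

One round of peeling gives a bound linear in $|D|/s$. This is too weak, because we will pay it once for every $|D|$ deletions. Two rounds give a quadratic bound.

\begin{lemma}[Anticipation]\label{lem:ant}
Let $1\le K\le s^{1/4}$ and $4\le4h\le\ell\le s$. Given $V\subseteq[s]$, one can compute in time $\tO(s^{10})$ sets $C_0,C_1,\dots,C_r\subseteq[s]$, each of size at most $2s/K$, where $r=\tO(s/\ell)$, with the following property. Call a row $x\in[n]$ \emph{prepared} if
\[
|N_x\cap(V\setminus C_0)|\le\ell\qquad\text{or}\qquad|N_x\cap(V\setminus C_i)|\le2h\ \text{ for some }i\ge1.
\]
Then w.h.p., simultaneously for all $D\subseteq[s]$ with $|D|\le s/K^3$, at most $(8H^2+1)\,n/K^4$ unprepared rows satisfy $|N_x\cap(V\setminus D)|\le h$.
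\end{lemma}

\begin{proof}
\emph{Construction.}
Draw a multiset $X$ of $m=\Theta(K^8(s^2+\log n))$ independent uniform rows. Apply Lemma~\ref{lem:peel} to the sets $N_x\cap V$, $x\in X$, with unit weights, and call the result $C_0$. For every row $x\in[n]$, let $B_x=N_x\cap(V\setminus C_0)$.

For each column $y$, define weights $w_y(x)=1/|B_x|$ if $y\in B_x$, and $w_y(x)=0$ otherwise. Their total over $X$ is the final load of $y$ in the first round, so
\begin{equation}\label{eq:load}
w_y(X)\le mHK/s.
\end{equation}
Apply Lemma~\ref{lem:peel} to $(B_x)_{x\in X}$ with the weights $w_y$, and call the result $P_y$. Finally, draw $r=\Theta((s/\ell)\log n)$ independent uniform columns $y_1,\dots,y_r$, and put $C_i=C_0\cup P_{y_i}$.

Only the rows in $X$ are read. There are $s+1$ peelings. Each uses $O(ms^2)$ arithmetic operations on numbers that have $\tO(s)$ bits after clearing denominators. Since $m=\tO(s^4)$, the time is $\tO(s^{10})$.

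\emph{Exposed rows.}
Say that a column $y$ \emph{serves} a row $x$ if $y\in B_x$ and $|B_x\setminus P_y|\le2h$. Say that $x$ is \emph{exposed to $D$} if
\[
|B_x|>\ell,\qquad|B_x\setminus D|\le h,\qquad\text{and at most $|B_x|/2$ columns serve $x$.}
\]
W.h.p., every row served by more than $\ell/2$ columns is served by some $y_i$, and is therefore prepared. Consequently every unprepared row with $|N_x\cap(V\setminus D)|\le h$ is exposed to $D$. It remains to count the exposed rows.

\emph{Counting in the sample.}
Let $x\in X$ be exposed to $D$. The number of columns $y\in B_x\cap D$ that do not serve $x$ is at least
\[
|B_x|-h-|B_x|/2\ \ge\ |B_x|/4.
\]
For each such $y$, the set $B_x\setminus P_y$ has more than $2h$ elements, of which at most $h$ lie outside $D$. So at least half of this set lies in $D$. Hence $x$ contributes at least $1/8$ to the left side of
\[
\sum_{y\in D}\ \sum_{x\in X:\ B_x\not\subseteq P_y}w_y(x)\,\frac{|(B_x\setminus P_y)\cap D|}{|B_x\setminus P_y|}
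\ \le\ \sum_{y\in D}w_y(X)\,\frac{HK|D|}{s}
\ \le\ m\Bigl(\frac{HK|D|}{s}\Bigr)^2
\ \le\ \frac{mH^2}{K^4}.
\]
The first two inequalities are \eqref{eq:peel} and~\eqref{eq:load}. Thus at most an $8H^2/K^4$ fraction of $X$ is exposed to $D$.

\emph{Counting in the matrix.}
The set of exposed rows is determined by the tuple $(V,C_0,P_1,\dots,P_s,D)$, and there are at most $2^{s(s+3)}$ such tuples. Fix one. By Hoeffding's inequality, the fractions of exposed rows in $X$ and in $[n]$ differ by more than $K^{-4}$ with probability at most $2e^{-2m/K^8}$. By the choice of $m$ and a union bound, w.h.p.\ this happens for no tuple. In particular, it happens for none of the tuples that contain the sets computed from $X$. The claimed bound follows.
\end{proof}

\subsection{A Fixed Matrix with Changing Vectors}

\begin{definition}\label{def:adm}
Powers of two $K,\lambda_1,\lambda_2,s$ are \emph{admissible} if
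\[
K\ge2,\qquad K^4\le\lambda_1,\qquad2\lambda_1\le\lambda_2,\qquad K\lambda_2\le s\le n^{0.01},
\]
and if, on $n\times s$ matrices, $\lambda_1$-listing has speedup $K^4$ and $\lambda_2$-listing has speedup $\lambda_1K^4$.
\end{definition}

\begin{lemma}\label{lem:vec}
Fix admissible parameters and rows $N_1,\dots,N_n\subseteq[s]$. One can maintain a collection of sets $W\subseteq[s]$ under three operations:
\begin{itemize}
\item create a new set with given contents;
\item insert or delete one element of a set;
\item given $x$ and a set $W$, test whether $N_x\cap W=\emptyset$.
\end{itemize}
Any $a$ creations, $u$ updates and $q$ tests take total time $\tO(ns^2+a\,ns/K^4+u\,n/K+q\,s/K)$.
\end{lemma}

\begin{proof}
All sets share one instance of $\lambda_1$-listing and one of $\lambda_2$-listing. The additive terms in their running times are $\tO(ns^2)$. Put
\[
\ell=s/\lambda_1,\qquad h=s/(2\lambda_2),\qquad g=s/K^3.
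\]
Then $4\le4h\le\ell\le s/K$. We divide the life of each set $W$ into \emph{epochs} of $g$ updates. Within an epoch, let $V$ be the value of $W$ at its start, and let $D$ be the set of elements updated so far. Thus $V\setminus D\subseteq W\subseteq V\cup D$.

\emph{Starting an epoch.}
Apply Lemma~\ref{lem:ant} to $V$. Ask the $\lambda_1$-listing query $V\setminus C_0$ and the $r=\tO(\lambda_1)$ queries $V\setminus C_1,\dots,V\setminus C_r$ of $\lambda_2$-listing. The rows that appear in the answers are exactly the prepared rows. For each of them, keep a pointer to one set $C_i$ for which it appeared, and to the list $N_x\cap(V\setminus C_i)$. Together these form a \emph{candidate set} for $x$, by which we mean a superset of $N_x\cap V$ of size $O(s/K)$. The cost is
\[
\tO\Bigl(s^{10}+\frac{ns}{K^4}+\lambda_1\cdot\frac{ns}{\lambda_1K^4}\Bigr)=\tO(ns/K^4).
\]

\emph{Testing a row $x$.}
If $x$ has a candidate set, check its elements and those of $D$ for membership in $N_x\cap W$. This gives the correct answer in time $O(s/K)$.

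Otherwise, check $O((s/h)\log n)=\tO(\lambda_2)=\tO(s/K)$ random columns. If one of them lies in $N_x\cap W$, we are done. If none does, we \emph{scan} the row: we compute $N_x\cap V$ in time $O(s)$, keep it as the candidate set of $x$ for the rest of the epoch, and answer as before. W.h.p., scans occur only when $|N_x\cap W|\le h$. In that case $|N_x\cap(V\setminus D)|\le h$, and so $|N_x\cap V|\le h+g=O(s/K)$, as required.

\emph{Total cost.}
Let $D^*$ be the value of $D$ at the end of the epoch, so $|D^*|\le g$. A row is scanned at most once per epoch. Every scanned row is unprepared and satisfies $|N_x\cap(V\setminus D^*)|\le h$. By Lemma~\ref{lem:ant}, there are $\tO(n/K^4)$ such rows, and their scans cost $\tO(ns/K^4)$. There are at most $a+u/g$ epochs, and $(u/g)\cdot ns/K^4=un/K$.
\end{proof}

\subsection{Changing Both Sides}\label{sec:both}

\begin{lemma}\label{lem:both}
If $K,\lambda_1,\lambda_2,s$ are admissible, then $K$ is achievable.
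\end{lemma}

\begin{proof}
Note that $s\le n^{0.01}$ and $n/K\ge n^{0.99}$. Split the universe $[n]$ into $K$ \emph{intervals} of length $n/K$, and split these into \emph{blocks} of length $s$. To answer a query $(i,j)$, it suffices to determine which intervals meet $A_i\cap A_j$, since the first of them can be scanned in time $O(n/K)$.

We work in phases of $\lceil n^{1.94}\rceil$ updates. At the start of a phase, take a snapshot $\hat A_i$ of each set. Compute $|\hat A_i\cap\hat A_j\cap I|$ for all pairs $(i,j)$ and all intervals $I$, using $K$ applications of Strassen's algorithm \cite{Str69}. For each block $B$, start an instance of Lemma~\ref{lem:vec} with the rows $\hat A_i\cap B$. Including the additive terms of these instances, this costs $\tO(Kn^{2.81}+n^2s)=\tO(n^{2.82})$. For every phase but the first, that is $\tO(n^{0.88})$ per update of the preceding phase.

For each set we record the positions updated in the current phase. A set is \emph{quiet} while it has received at most $n^{0.98}$ updates in the phase. It is \emph{busy} once it has received more than $n/K$. Only $O(n^{0.96})$ sets are not quiet. We maintain the following.
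\begin{itemize}
\item For all non-quiet sets $A_i,A_j$ and all intervals $I$, we keep the current value $|A_i\cap A_j\cap I|$. When a set ceases to be quiet, computing its values costs $O(n^{1.96})$, which is $O(n^{0.98})$ per update it has received. Each later update costs $O(n^{0.96})$.
\item For each busy set $A_j$ and each block $B$, we keep $A_j\cap B$ in the instance of $B$. When a set becomes busy, the $n/s$ creations cost $\tO(n^2/K^4)$, which is $\tO(n/K^3)$ per update it has received. Each later update affects one block and costs $\tO(n/K)$.
\end{itemize}

Consider a query $(i,j)$. If neither set is quiet, we read the maintained values. Otherwise, assume by symmetry that $A_i$ is quiet.

If $A_j$ is not busy, we take the $K$ snapshot counts and correct them at the $O(n/K)$ positions where either set was updated.

If $A_j$ is busy, we scan the blocks in which $A_i$ was updated, in time $O(n^{0.98}s)=O(n/K)$. Every other block $B$ has $A_i\cap B=\hat A_i\cap B$, so one test of Lemma~\ref{lem:vec} decides whether it meets $A_i\cap A_j$. These tests cost $(n/s)\cdot\tO(s/K)=\tO(n/K)$.
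\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dsi}]
By Lemma~\ref{lem:both}, it suffices to exhibit admissible parameters. In both cases, we let $K$ be the largest power of two for which the value of $s$ below is at most $n^{0.01}$.

For the unconditional statement, take $\lambda_1=K^{16}$, $\lambda_2=K^{80}$ and $s=2^{4\log^2\lambda_2}$. Lemma~\ref{lem:lw} gives the speedups $K^4$ and $K^{20}=\lambda_1K^4$. Here $K=2^{\Omega(\sqrt{\log n})}$.

For the conditional statement, let $p=\lceil2/\epsilon\rceil$, and take $\lambda_1=K^{4p}$, $\lambda_2=(\lambda_1K^4)^p$ and $s=K\lambda_2$. Lemma~\ref{lem:cond} gives the required speedups, because $p\epsilon/2\ge1$. Since $s=K^{4p(p+1)+1}$, we have $K=n^{\Omega(\epsilon^2)}$.
\end{proof}

\section{Completeness of Fully Dynamic Problems}\label{sec:full}

From now on, $K$ is any achievable function. Note that $n^{2.82}\le n^3/K$, so $\tO(n^2)$ operations of \DSI{} take time $\tO(n^3/K)$.

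\paragraph{Reachability, Connectivity and Distances.}

\begin{lemma}\label{lem:bfs}
Consider a directed graph $G$ under edge updates, and a vertex set $S$ under insertions and deletions. Using $O(1)$ operations of \DSI{} per update, one can compute all distances from or to a given vertex in $G[S]$ with $O(n)$ operations of \DSI{} and $O(n)$ additional time.
\end{lemma}

\begin{proof}
Store the out-neighborhood and the in-neighborhood of each vertex as sets, together with an auxiliary set $W$. To search from $v\in S$, fill $W$ with $S\setminus\{v\}$ and run breadth-first search. When a vertex $x$ leaves the queue, repeatedly ask for an element of $W$ in its out-neighborhood, delete that element from $W$, and append it to the queue. Each vertex is the answer to at most one query and causes at most one unsuccessful query. At the end, empty $W$. For distances to $v$, use the in-neighborhoods.
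\end{proof}

\paragraph{Triangle Detection.}

\begin{lemma}\label{lem:tri}
One can maintain whether an undirected graph contains a triangle, over $t_u$ edge updates, with $O(n^2+t_u)$ operations of \DSI.
\end{lemma}

\begin{proof}
Insert the initial edges one at a time. We partition the edges into a triangle-free subgraph $T$, whose neighborhoods are stored as sets, and a waiting list. A new edge joins the list, and a deleted edge leaves the part that holds it.

After every update, repeat the following while the list is nonempty. Take its first edge $uv$. If $u$ and $v$ have no common neighbor in $T$, move the edge to $T$; otherwise stop. Afterwards, the graph has a triangle exactly if the list is nonempty. Each inserted edge moves at most once, and each update causes at most one query that moves no edge.
\end{proof}

\begin{corollary}\label{cor:full}
Theorem~\ref{thm:main} holds for the first six rows of Table~\ref{tab}.
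\end{corollary}

\begin{proof}
One search as in Lemma~\ref{lem:bfs} answers a query for subgraph connectivity, reachability or distance. Two searches decide strong connectivity. Together with Lemma~\ref{lem:tri}, this shows that all six problems are solved with saving $K$. Theorem~\ref{thm:dsi} now gives part~2 and the ``if'' direction of part~1.

For the other direction, suppose that one of the problems has saving $n^{\Omega(1)}$. If it is set intersection, store the rows of $M$ and the current vector as sets. Then $O(n^2)$ operations solve \OMv{} in truly subcubic time. For each graph problem, the reduction cited in Table~\ref{tab} solves \OuMv, for an $n\times n$ matrix and $n$ pairs of vectors, with $O(n)$ vertices, $O(n^2)$ updates and $O(n^3/Q)$ queries. So \OuMv{} has a truly subcubic algorithm. By \cite[Theorem 2.7]{HKNS15}, this refutes Conjecture~\ref{conj}.
\end{proof}

\section{Completeness for Total Update Time of Partially Dynamic Problems}\label{sec:part}

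We first show how to maintain a Boolean matrix product.

\begin{lemma}\label{lem:prod}
Let $A$ and $B$ be $n\times n$ Boolean matrices whose entries change one at a time, either only from $0$ to $1$ or only from $1$ to $0$. One can maintain $C=AB$ explicitly, and report its changes after each update, in total time $\tO(n^3/K)$.
\end{lemma}

\begin{proof}
\emph{Increasing entries.}
Start from zero matrices and treat the initial ones as updates. Store as sets the rows of $B$, the columns of $A$, and the positions of the zeros in each row and each column of $C$. When $A_{ik}$ becomes $1$, repeatedly ask for an index $j$ with $B_{kj}=1$ and $C_{ij}=0$, and set $C_{ij}=1$. Changes of $B$ are symmetric. Every successful query sets a new entry of $C$, so there are $O(n^2)$ operations.

\emph{Decreasing entries.}
Relabel the middle index by a uniformly random permutation, and store the rows of $A$ and the columns of $B$ as sets. A \emph{witness} of $(i,j)$ is an index $k$ with $A_{ik}=B_{kj}=1$. For each pair with $C_{ij}=1$, keep its least witness $k$, and register the pair with the entries $A_{ik}$ and $B_{kj}$. When an entry becomes $0$, make one query for each pair registered with it. Either register the pair with its new least witness, or set $C_{ij}=0$. Report the changes in sorted order, so that the output does not depend on the permutation.

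Fix the update sequence, and extend it until both matrices are zero. The witnesses of $(i,j)$ then disappear one at a time, in a fixed order $k_1,\dots,k_w$. The loss of $k_t$ causes a query exactly if $k_t$ has the least label among $k_t,\dots,k_w$. For a random permutation these record events are independent, with probabilities $1/(w-t+1)$. So w.h.p.\ every pair causes $O(\log n)$ queries.
\end{proof}

In the next two lemmas, $A$ is the adjacency matrix of a directed graph, with ones added on the diagonal.

\paragraph{Transitive Closure.}

\begin{lemma}\label{lem:tc}
Incremental and decremental transitive closure can be solved with total update time $\tO(n^3/K)$ and constant query time.
\end{lemma}

\begin{proof}
Maintain $A^2,A^4,A^8,\dots$ by a chain of $\lceil\log n\rceil$ instances of Lemma~\ref{lem:prod}. The last matrix is the transitive closure.
\end{proof}

\paragraph{Shortest Paths.}

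\begin{lemma}\label{lem:apsp}
Incremental and decremental exact all-pairs distances can be maintained with total update time $\tO(n^3/\sqrt K)$ and query time $\tO(n/\sqrt K)$. Distances from one fixed source can be queried in constant time.
\end{lemma}

\begin{proof}
Let $L_0=\max\{2,\lceil\sqrt K\rceil\}$ and $L_{k+1}=\lfloor3L_k/2\rfloor$. Stop at the first level with $L_k\ge n$, so that there are $O(\log n)$ levels. Let $d_k(x,y)$ be $\dist(x,y)$ if this is at most $L_k$, and $\infty$ otherwise. We maintain $A,A^2,\dots,A^{L_0}$ by Lemma~\ref{lem:prod}. This gives $d_0$ for all pairs in total time $\tO(L_0n^3/K)=\tO(n^3/\sqrt K)$.

Order the vertices randomly. Let $Z_k$ consist of the fixed source and the first $\min\{n,\lceil c\,n\log n/L_k\rceil\}$ vertices, where $c$ is a large constant. Then $Z_{k+1}\subseteq Z_k$.

A shortest path of length $d\in(L_k,L_{k+1}]$ has $2L_k-d+1>L_k/2$ vertices that split it into two parts of length at most $L_k$. Fix one shortest path for each pair and each time. W.h.p., for every $k$, each of these paths with length in $(L_k,L_{k+1}]$ has such a splitting vertex in $Z_k$. Therefore $d_{k+1}(x,y)$ equals
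\begin{equation}\label{eq:hub}
\min\Bigl\{d_k(x,y),\ \min_{z\in Z_k}\bigl(d_k(x,z)+d_k(z,y)\bigr)\Bigr\}
\end{equation}
if this value is at most $L_{k+1}$, and it is $\infty$ otherwise.

We maintain $d_{k+1}(x,y)$ for the pairs that have an endpoint in $Z_{k+1}$, by keeping the terms of~\eqref{eq:hub} in a heap. Every value that occurs in these terms is maintained at level $k$. The heaps of level $k+1$ hold $\tO(n^3/L_k^2)$ terms in total. Distances change monotonically, so each term changes $O(L_k)$ times. Hence the level costs $\tO(n^3/L_k)\le\tO(n^3/\sqrt K)$.

For a query $(x,y)$, return the least of $d_0(x,y)$ and the sums $d_k(x,z)+d_k(z,y)$ over all $k$ and all $z\in Z_k$. None of these $\tO(n/\sqrt K)$ values is below $\dist(x,y)$, and by the splitting property one of them equals it. Distances from the source are stored explicitly at the last level.
\end{proof}

\paragraph{Bipartite Matching.}

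\begin{lemma}\label{lem:match}
The size of a maximum matching in an incremental bipartite graph can be maintained in total time $\tO(n^3/K)$.
\end{lemma}

\begin{proof}
Insert the initial edges one at a time. We keep a matching and an alternating search from all free left vertices. As sets we store the neighborhoods of the left vertices and the set $W$ of unreached right vertices.

When a left vertex $x$ is reached, repeatedly ask for a neighbor $y\in W$, delete $y$ from $W$, and record $x$ as its parent. If $y$ is matched, its mate is reached. If $y$ is free, augment along the parent pointers and start a new search. When an edge $xy$ is inserted with $x$ reached and $y\in W$, continue the search through $y$.

After each update, the search runs until it is exhausted. There is then no augmenting path, so the matching is maximum. There are at most $n+1$ searches. Each uses $O(n)$ operations of \DSI, and each insertion adds $O(1)$ operations.
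\end{proof}

\begin{corollary}\label{cor:part}
Theorem~\ref{thm:main} holds for the last five rows of Table~\ref{tab}.
\end{corollary}

\begin{proof}
By Lemmas~\ref{lem:tc}, \ref{lem:apsp} and~\ref{lem:match}, these problems are solved with saving $\sqrt K$. So Theorem~\ref{thm:dsi} gives part~2 and the ``if'' direction of part~1. For the other direction, take the reductions cited in Table~\ref{tab} in their dense case. They solve \OuMv{} with $O(n)$ vertices, $O(n^2)$ updates and $O(n^3/Q)$ queries, and we conclude as in Corollary~\ref{cor:full}.
\end{proof}

\section{Further Discussions}\label{sec:further}

\subsection{The Cubic Bottleneck}

\begin{lemma}\label{lem:fix}
Fix a finite system of inclusions $X\supseteq YZ$ between $n\times n$ Boolean matrices, where the factors may be transposed. Given initial matrices, the least solution containing them can be computed in time $\tO(n^3/K)$.
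\end{lemma}

\begin{proof}
Maintain each right-hand side by the incremental part of Lemma~\ref{lem:prod}. Whenever a product acquires a one, put the corresponding entry of its left-hand side into a queue. While the queue is nonempty, remove an entry. If it is still zero, set it to one and pass this update to all products in which its matrix occurs. Every entry that we set is forced by the system, and all inclusions hold once the queue is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
By Theorem~\ref{thm:dsi}, it suffices to express each problem as in Lemma~\ref{lem:fix}.

CFL reachability asks which pairs of vertices of an edge-labeled $n$-vertex graph are joined by a walk that spells a word of the language. Put the grammar into Chomsky normal form, and use one matrix $R_X$ for each nonterminal $X$. A rule $X\to a$ puts the edges labeled $a$ into $R_X$, and a rule producing the empty word puts the diagonal into $R_X$. A rule $X\to YZ$ becomes the inclusion $R_X\supseteq R_YR_Z$.

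For a fixed 2NPDA and an input of length $n$, the pairs of a state and a head position form a graph on $O(n)$ vertices, whose edges are labeled by stack operations. Acceptance is CFL reachability in this graph for a fixed language of well-matched stack operations (see \cite{CMS22}).

Andersen's analysis on $n$ variables computes the least points-to relation $P$. A statement $a=\&b$ puts $(a,b)$ into $P$. Statements $a=b$, $a={*b}$ and ${*a}=b$ put $(a,b)$ into matrices $E$, $L$ and $S$, respectively. The inclusions are $P\supseteq EP$, $E\supseteq LP$ and $E\supseteq P^\top S$.
\end{proof}

\subsection{Open Problems}\label{sec:open}

The central question remains Conjecture~\ref{conj} itself. By Theorem~\ref{thm:main}, it can now be studied through any row of Table~\ref{tab}.

\paragraph{Sparse Graphs.}
The lower bounds of \cite{HKNS15} hold at many densities. All of them follow from the hardness of any problem in our table, but our converse only beats the bounds for dense graphs. Would the failure of the conjecture give total update time $(mn)^{1-\epsilon}$ for decremental single-source distances when, say, $m=n^{3/2}$?

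\paragraph{Other Problems.}
We have no converse for decremental or fully dynamic exact matching, or for the other problems of \cite{HKNS15} that are absent from Table~\ref{tab}. For matching, it would suffice to compute a maximum matching with $n^{1+o(1)}$ operations of \DSI{} and truly subquadratic additional time.

\paragraph{Deterministic and Worst-Case Bounds.}
Our reduction is randomized, and its time bounds are amortized. We do not know whether either feature is necessary.

\end{document}
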